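\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1 :} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Non-factorizability of automorphic periods\\ over non-spherical subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the Chevalley involution and a simple relative trace formula to prove a converse to the principle that Euler products come from spherical subgroups. Let $H$ be a non-spherical reductive subgroup of a split semisimple group $G$ over a number field. Under an ellipticity condition, whose role is to supply cusp forms with nonzero period, there are infinitely many cuspidal representations whose $H$-period fails to factor at every place of a prescribed finite set, although they are unramified there. In particular the triple product period is not Eulerian on $PGL_n$ for $n\geq 3$, nor on any split simple group not of type $A_1$. For suitable forms of $G$ which are compact at the real places no ellipticity condition is needed, and factorization at a real place characterizes the spherical subgroups.
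\end{abstract}

\section{Periods and Euler products}

Let $G$ be a connected semisimple group over a number field $k$, and $H$ a connected reductive $k$-subgroup. Write $\A$ for the adeles of $k$, and $[G]=G(k)\backslash G(\A)$. By a cuspidal representation we mean an irreducible subrepresentation $\pi$ of $L^2_{\rm cusp}([G])$. The period
$$\ell(\phi)=\int_{[H]}\phi(h)\,dh$$
converges absolutely on the smooth vectors of $\pi$, cf.\ [AGR]. For a place $v$, write $\pi=\pi_v\otimes\pi^v$. We say that $\ell$ {\it factors at $v$} on $\pi$ if there are linear forms $\ell_v$ and $\ell^v$ such that
$$\ell(e\otimes z)=\ell_v(e)\,\ell^v(z)$$
for all smooth $e\in\pi_v$ and $z\in\pi^v$. A period which is Eulerian, i.e., a product of local linear forms, factors at every place. So does the zero form.

The subgroup $H$ is {\it spherical} if a Borel subgroup of $G$ has an open orbit on $H\backslash G$ over $\bar k$. The following is known about the relation between the two notions.

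\begin{enumerate}
\item {\bf Local uniqueness is sufficient.} If $\dim{\rm Hom}_{H(k_v)}(\pi_v,\C)\leq 1$, then $\ell$ factors at $v$. This is the starting point of Piatetski-Shapiro [PS], and the reason why the general theory of periods in [S] and [SV] is built on spherical subgroups. For instance the triple product period on $PGL_2$ is Eulerian by the uniqueness of trilinear forms, cf.\ [P1], and Ichino [I] gives an exact formula for it.

\item {\bf Local uniqueness is not necessary.} Periods of cusp forms on $GL_n$ over unitary groups are Eulerian although the local multiplicities can exceed one, cf.\ [J], [FLO]. Piatetski-Shapiro and Rallis [PR] obtain Euler products from integrals which unfold to non-unique models.

\item {\bf Non-factorizable periods exist.} Anandavardhanan and Prasad [AP] found them for $SL_2(k)\subset SL_2(k')$, with $k'/k$ quadratic, on certain monomial representations. This pair is spherical, and the failure comes from the structure of $L$-packets.
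\end{enumerate}

It is generally expected that periods do not factor outside the spherical range. For integrals involving Fourier coefficients, see the discussion of the dimension equation in [G] and [FG], and the introduction of [GGKPS]. Because of item 2, this expectation cannot be proved by computing local multiplicities. We know of no earlier proof for reductive subgroups in general, or even for the triple product on $PGL_3$. Here we give a proof by a global argument. Sphericity enters only through the following theorem, cf.\ [VK].

\begin{theorem}(Vinberg-Kimelfeld)
The reductive subgroup $H$ is spherical if and only if $\dim V^H\leq 1$ for every irreducible algebraic representation $V$ of $G$ over $\bar k$.
\end{theorem}

There are pairs $(G,H)$ for which all cuspidal periods vanish, cf.\ [AGR], so for isotropic $G$ we need a condition that produces nonzero ones. Let $\fh^\perp\subset\fg$ be the orthogonal complement of the Lie algebra of $H$ for the Killing form $\langle\ ,\ \rangle$. The condition is:

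\begin{quote}
{\bf (E)} $\fh^\perp(k)$ contains a regular semisimple element whose centralizer in $G$ is anisotropic over $k_w$ for infinitely many places $w$.
\end{quote}

It passes from $H$ to its subgroups, and it can be checked modulo a single large prime, as we do in section 5.

\begin{theorem}
Let $G$ be split, and let $H$ be a non-spherical subgroup satisfying (E). Let $S$ be a nonempty finite set of places of $k$. Then there are a finite place $u\notin S$ and infinitely many non-isomorphic cuspidal representations $\pi$ of $G(\A)$ such that:
\begin{enumerate}
\item $\pi_u$ is supercuspidal, and $\pi_w$ is unramified at every place $w\neq u$;
\item the period $\ell$ on $\pi$ does not factor at any place $v\in S$.
\end{enumerate}
\end{theorem}

At an Archimedean place, unramified means that there is a nonzero vector fixed by a maximal compact subgroup. Theorem 3 in section 6 is the analogue for compact forms, and does not need (E).

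The proof runs as follows. The Chevalley involution turns the spectral side of a relative trace formula into a sum of terms $\ell\otimes\ell$, with no complex conjugation. If $\ell$ factors at $v$, such a term does not change when its two arguments are exchanged at $v$ alone. The geometric side is a sum over rational points, and the invariants of a rational point at $v$ are determined by its invariants at any other place. When $H$ is not spherical, this prevents the geometric side from having the same symmetry.

Several ingredients are borrowed. Constructions of cusp forms with a nonzero period and a given supercuspidal component, with control of the other places, are in [HM], [P2] and [PSP]. The use of weak approximation for this purpose, and of groups compact at infinity, is in [P2]. The characters of congruence subgroups that we use go back to G\'erardin [Ge] and Howe [Ho], and we apply Gelfand's trick to them. Transposing one tensor factor is a familiar test for product states in quantum information theory, cf.\ [Pe], and [CFR] for its real form.

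\section{Exchanging local components}

Until section 6, $G$ is split. We fix a Chevalley model with split maximal torus $T_0$. Let $\theta$ be the Chevalley involution, so that $\theta(t)=t^{-1}$ on $T_0$ and $\theta(x_\alpha(s))=x_{-\alpha}(-s)$ for the simple roots $\alpha$. Put $\sigma(g)=\theta(g)^{-1}$. For $PGL_n$, $\sigma$ is the transpose.

Let $K_w=G(\OO_w)$ for finite $w$. For Archimedean $w$ let $K_w$ be the maximal compact subgroup $\{g:\theta(g)=\bar g\}$. As $G(k_w)=K_wT_0(k_w)K_w$, we have at every place
\begin{equation}\label{gelfand}
\theta(K_w)=K_w,\qquad \sigma(g)\in K_wgK_w\quad\text{for all } g\in G(k_w).
\end{equation}
Call a function on $G(k_w)$ {\it admissible} if it is the convolution of two nonnegative bi-$K_w$-invariant functions in $C_c^\infty(G(k_w))$. For any $g$ there is an admissible function which is positive at $g$.

Let
$$I=\{q\in k[G]\ :\ q(h^{-1}g\,\theta(h'))=q(g)\ \text{ for all } h,h'\in H\}.$$
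This algebra is finitely generated, since $H\times H$ is reductive, and its formation commutes with extension of scalars.

We denote right translation by $R$. For $f\in C_c^\infty(G(\A))$, the operator $R(f)$ on $L^2([G])$ has kernel $\Phi_f(x,y)=\sum_{\gamma\in G(k)}f(x^{-1}\gamma y)$. We say that $f$ is {\it $S$-symmetric} if there is an expansion
\begin{equation}\label{expansion}
\Phi_f(x,\theta(y))=\sum_j\phi_j(x)\,\phi'_j(y)
\end{equation}
with the following properties:
\begin{itemize}
\item $\phi_j$ and $\phi'_j$ are smooth vectors in the same cuspidal representation $\pi_j$;
\item for each $v\in S$ they have the form $e\otimes z$ and $e\otimes z'$, with the same $e\in\pi_{j,v}$;
\item $\sum_j\int_{[H]\times[H]}|\phi_j(ha)\phi'_j(h'b)|\,dh\,dh'<\infty$ for all $a,b\in G(\A)$.
\end{itemize}
For such $f$ put
\begin{equation}\label{B}
\begin{split}
B(a,b)&=\int_{[H]\times[H]}\Phi_f(ha,\theta(h'b))\,dh\,dh'\\
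&=\int_{[H]\times[H]}\sum_{\gamma\in G(k)}f\big(a^{-1}\cdot h^{-1}\gamma\,\theta(h')\cdot\theta(b)\big)\,dh\,dh'.
\end{split}
\end{equation}
A term of the last sum vanishes unless $x=h^{-1}\gamma\,\theta(h')$ lies in $a\,{\rm supp}(f)\,\sigma(b)$. For $J\subset S$, let $B_J(a,b)$ be the value of $B$ on the pair obtained from $(a,b)$ by exchanging $a_v$ and $b_v$ for all $v\in J$.

\begin{lemma}
Let $f$ be $S$-symmetric, and suppose that
$$\sum_{J\subset S}(-1)^{|J|}B_J(a,b)\neq0$$
for some $a,b$. Then on some $\pi_j$ the period does not factor at any place of $S$.
\end{lemma}

\pf{Proof} We have $B(a,b)=\sum_j\ell(R(a)\phi_j)\,\ell(R(b)\phi'_j)$. If $\ell$ factors on $\pi_j$ at some $v\in S$, the $j$-th term is
$$\ell_v(a_ve)\,\ell_v(b_ve)\cdot\ell^v(a^vz)\,\ell^v(b^vz').$$
This is symmetric in $a_v$ and $b_v$, so it contributes zero to the alternating sum. \eop

We now describe the test function at $u$. Call a finite place $w$ {\it good} if its residue characteristic divides neither the order of the Weyl group nor the discriminant of the Killing form of the Chevalley model. At a good place, call $X\in\fg(k_w)$ {\it integrally elliptic} if $X\in\fg(\OO_w)$, the reduction of $X$ is regular semisimple, and the centralizer of this reduction is an anisotropic torus over the residue field. The centralizer of $X$ in the group scheme $G_{\OO_w}$ is then a maximal torus $T$; for connectedness see [St].

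A regular semisimple $X\in\fg(k)$ is integral with regular semisimple reduction at almost all places. At such a good place it is integrally elliptic exactly when its centralizer is anisotropic over $k_w$, that is, when Frobenius fixes no nontrivial character of the centralizer. The Chebotarev density theorem therefore gives:

\begin{quote}
$(*)$ If $X\in\fg(k)$ is a $k_w^*$-multiple of an integrally elliptic element at one good place $w$, then $X$ is integrally elliptic at infinitely many places.
\end{quote}

Let $X$ be integrally elliptic at $w$. Let $\varpi$ be a uniformizer, and $\psi$ a character of $k_w$ which is trivial on $\OO_w$ but not on $\varpi^{-1}\OO_w$. Let $G_r$ be the kernel of $G(\OO_w)\to G(\OO_w/\varpi^r)$. We always take $r$ so large that $\log:G_r\to\varpi^r\fg(\OO_w)$ is a bijection inducing the canonical isomorphism $G_r/G_{2r}\cong\varpi^r\fg(\OO_w)/\varpi^{2r}\fg(\OO_w)$. Then
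$$\chi(\kappa)=\psi\big(\varpi^{-2r}\langle X,\log\kappa\rangle\big)$$
is a character of $G_r$.

Finally, the gradient $\nabla P(g)\in\fg$ of a regular function $P$ on $G$ is defined by $\langle\nabla P(g),Y\rangle=\frac{d}{ds}P(g\exp sY)|_{s=0}$.

The proof below uses lemmas 2 to 5, which are proved in the next two sections.

\pf{Proof of theorem 2} We construct $f$, $a$ and $b$ so that $B(a,b)>0$ while $B_J(a,b)=0$ for all nonempty $J\subset S$.

\begin{enumerate}
\item {\it The places in $S$.} For $v\in S$ fix an admissible $f_v$ with $f_v(1)>0$, and let $\Omega_v$ be its support. Since $H$ is not spherical, lemma 2 gives $p\in I$ and $a_v,b_v\in G(k_v)$ such that
$$|p(a_v\sigma(b_v))|_v>M_v,\qquad\text{where } M_v=\max_{\omega\in\Omega_v}|p(b_v\,\omega\,\sigma(a_v))|_v.$$
Hence the open set
$$\mathcal U_v=\{g\in G(k_v)\ :\ f_v(a_v^{-1}g\,\theta(b_v))>0,\ \ |p(g)|_v>M_v\}$$
is nonempty, as it contains $a_v\sigma(b_v)$.

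\item {\it The rational point.} By (E), $\fh^\perp$ contains an integrally elliptic element at some good place $u_0\notin S$. Lemma 5 gives $P\in I$ and a nonempty open set $\mathcal U_{u_0}\subset G(k_{u_0})$ on which $\nabla P$ is a nonzero multiple of an integrally elliptic element. The split group $G$ satisfies weak approximation. So there is $\gamma_0\in G(k)$ lying in $\mathcal U_v$ for all $v\in S\cup\{u_0\}$. Put $X=\nabla P(\gamma_0)\in\fg(k)$.

\item {\it The place $u$.} By $(*)$ there is a good place $u\notin S$ at which $X$ is integrally elliptic, $\gamma_0\in G(\OO_u)$, and $P\in\OO_u[G]$. Let $\chi$ be the character of $G_r\subset G(k_u)$ defined by $X$. For $\kappa\in G_r$ we have
$$P(\gamma_0\kappa)\equiv P(\gamma_0)+\langle X,\log\kappa\rangle\pmod{\varpi^{2r}},$$
and therefore
\begin{equation}\label{phase}
\chi(\kappa)=\psi\big(\varpi^{-2r}(P(\gamma_0\kappa)-P(\gamma_0))\big).
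\end{equation}
Let $f_u$ be $\bar\chi$ on $G_r$ and zero elsewhere. Put $a_u=\gamma_0$ and $b_u=1$.

\item {\it The other places.} For $w\notin S\cup\{u\}$ put $a_w=b_w=1$. Choose an admissible $f_w$ with $f_w(\gamma_0)>0$, equal to the characteristic function of $K_w$ for almost all $w$. By lemma 4, $f=\otimes f_w$ is $S$-symmetric. Moreover each $\pi_j$ in its expansion is unramified outside $u$ and contains $\chi$ at $u$.

\item {\it The choice of $r$.} Let $\rho$ be the map from $G$ to affine $m$-space given by generators of $I$. Consider the sets $a\,{\rm supp}(f)\,\sigma(b)$ and their analogues for the exchanged pairs. They all lie in one compact set $C\subset G(\A)$ which is independent of $r$. Since $k^m$ is discrete and closed in $\A^m$, the set $\rho(C)\cap k^m$ is finite. Take $r$ so large that $\rho(\gamma_0G_r)\subset k_u^m$ contains no point of this finite set except $\rho(\gamma_0)$.

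Suppose that $x=h^{-1}\gamma\,\theta(h')$ gives a nonzero term in some $B_J(a,b)$. Then $\rho(x)=\rho(\gamma)$ lies in $\rho(C)\cap k^m$, and $x_u\in\gamma_0G_r$. Hence $\rho(\gamma)=\rho(\gamma_0)$, and so
\begin{equation}\label{pin}
q(x_w)=q(\gamma_0)\qquad\text{for all } q\in I\text{ and all places } w.
\end{equation}

\item {\it The exchanged terms vanish.} If $v\in J$, such an $x$ has $x_v\in b_v\Omega_v\sigma(a_v)$. Then $|p(x_v)|_v\leq M_v<|p(\gamma_0)|_v$, contrary to (\ref{pin}). So $B_J(a,b)=0$ for nonempty $J$.

\item {\it The remaining term is positive.} For $J$ empty, write $x_u=\gamma_0\kappa$. By (\ref{pin}) we have $P(\gamma_0\kappa)=P(\gamma_0)$, so $\chi(\kappa)=1$ by (\ref{phase}). Thus every term of the sum in (\ref{B}) is nonnegative. The sum is continuous in $(h,h')$, and at $h=h'=1$ the term $\gamma=\gamma_0$ is positive. So $B(a,b)>0$.
\end{enumerate}

By lemma 1, for each large $r$ there is a cuspidal $\pi$, unramified outside $u$ and containing $\chi$ at $u$, whose period factors at no place of $S$. The matrix coefficient of a unit $\chi$-eigenvector of $\pi_u$ is supported on $T(\OO_u)G_r$ by lemma 3(b). Hence $\pi_u$ is supercuspidal, of formal degree at least ${\rm vol}(T(\OO_u)G_r)^{-1}$. This tends to infinity with $r$, so we obtain infinitely many non-isomorphic $\pi$. \eop

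\section{Non-spherical subgroups}

Let $V$ be an irreducible algebraic representation of $G$. It is defined over $k$, and its twist by $\theta$ is isomorphic to its dual. So $V$ has a nondegenerate bilinear form with
$$(gx,y)=(x,\sigma(g)y).$$
Distinct weight spaces are orthogonal, since $\sigma$ fixes $T_0$ pointwise. In particular the form is nonzero on the highest weight line, and is therefore symmetric. For $\xi,\eta\in V^H$ put $p_{\xi,\eta}(g)=(g^{-1}\xi,\eta)$. Then
\begin{equation}\label{pxy}
p_{\xi,\eta}(a\,g\,\sigma(b))=(g^{-1}a^{-1}\xi,\ b^{-1}\eta),\qquad p_{\xi,\eta}\circ\sigma=p_{\eta,\xi}.
\end{equation}
Taking $a,b\in H$ shows that $p_{\xi,\eta}\in I$.

\begin{lemma}
If $H$ is not spherical, there is $p\in I$ with the following property. For every place $v$ and every nonempty compact set $\Omega\subset G(k_v)$, there are $a,b\in G(k_v)$ with
$$|p(a\,\sigma(b))|_v>\max_{\omega\in\Omega}|p(b\,\omega\,\sigma(a))|_v.$$
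\end{lemma}

\pf{Proof} By theorem 1 we can choose $V$ with $\dim V^H\geq2$. Let $\lambda$ be its highest weight, and let $x^+$ denote the component of weight $\lambda$ of $x\in V$.

Take a nonzero $\xi\in V^H$. As $V$ is irreducible and $G(k)$ is Zariski dense, there is $g_0\in G(k)$ with $(g_0\xi)^+\neq0$. As $\dim V^H\geq2$, there is a nonzero $\eta\in V^H$ with $(g_0\eta)^+=0$. Choose $g_1\in G(k)$ with $(g_1\eta)^+\neq0$, and put $p=p_{\xi,\eta}$.

Let $\mu$ be a strictly dominant cocharacter of $T_0$, and $N$ its pairing with $\lambda$. For $s\in k_v^*$ put $a=(\mu(s)g_0)^{-1}$ and $b=g_1^{-1}$. By (\ref{pxy}),
$$p(a\,\sigma(b))=(\mu(s)g_0\xi,\ g_1\eta),\qquad p(b\,\omega\,\sigma(a))=(\omega^{-1}g_1\xi,\ \mu(s)g_0\eta).$$
The first expression is a Laurent polynomial in $s$ of degree exactly $N$. The second has degree at most $N-1$, and its coefficients are bounded for $\omega\in\Omega$. Take $|s|_v$ large. \eop

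\section{Elliptic elements}

\begin{lemma}
Let $F=k_w$ for a good place $w$, and $\OO=\OO_w$. Let $X$ be integrally elliptic, with centralizer $T$, and let $\chi$ be the associated character of $G_r$.
\begin{enumerate}
\item[(a)] If $N$ is the unipotent radical of a proper parabolic $F$-subgroup, then $\chi$ is nontrivial on $G_r\cap N(F)$.
\item[(b)] If $g\in G(F)$ satisfies $\chi(\kappa)=\chi(g^{-1}\kappa g)$ for all $\kappa\in G_r\cap gG_rg^{-1}$, then $g\in T(\OO)G_r$.
\item[(c)] There is $n\in G(\OO)$ with $\Ad(n)\theta(X)=-X$ and $n\,\theta(n)=1$. The involution $\tilde\theta=\Int(n)\circ\theta$ inverts $T$, and $\chi\circ\tilde\theta=\bar\chi$.
\end{enumerate}
\end{lemma}

\pf{Proof} The lattice $L=\fg(\OO)$ is self-dual. We first note that the reduction $\bar X$ does not lie in the Lie algebra of any proper parabolic subgroup $Q$ defined over the residue field. Otherwise $\bar X$ would lie in the Lie algebra of a maximal torus of $Q$, and this torus would be its centralizer $\bar T$. A nontrivial rational character of $Q$ would then restrict to a nontrivial rational character of the anisotropic torus $\bar T$.

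(a) By the Iwasawa decomposition, the parabolic subgroup is $G(\OO)$-conjugate to a standard one, so it extends over $\OO$. If $\chi$ were trivial on $G_r\cap N(F)$, then $\bar X$ would be orthogonal to the nilradical of the reduced parabolic subalgebra. It would then lie in that subalgebra, which is impossible.

(b) The hypothesis says that $X-\Ad(g)X$ pairs $L\cap\Ad(g)L$ into $\varpi^r\OO$. So it lies in $\varpi^r(L+\Ad(g)L)$. Hence $X_1=\Ad(g)X_2$ for some $X_1,X_2\in X+\varpi^rL$.

Write $g=\kappa_1\mu(\varpi)\kappa_2$, with $\kappa_i\in G(\OO)$ and $\mu$ a cocharacter of $T_0$. Put $Y=\Ad(\kappa_2)X_2$. Both $Y$ and $\Ad(\mu(\varpi))Y$ lie in $L$. So the components of $Y$ of negative $\mu$-weight vanish modulo $\varpi$. If $\mu\neq0$, this puts a conjugate of $\bar X$ in a proper parabolic subalgebra. Therefore $\mu=0$ and $g\in G(\OO)$. The image of $g$ in $G(\OO/\varpi^r)$ centralizes $X$, so it lies in $T(\OO/\varpi^r)$. As $T$ is smooth, $g\in T(\OO)G_r$.

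(c) Over the ring of integers $\OO'$ of an unramified extension we have $T=gT_0g^{-1}$ for some $g\in G(\OO')$. Since $\theta=-1$ on the Lie algebra of $T_0$, the element $g\,\theta(g)^{-1}$ carries $\theta(X)$ to $-X$. The scheme of all elements with this property is thus a $T$-torsor over $\OO$. By Lang's theorem and Hensel's lemma it has an $\OO$-point $n$.

We can write $n=g\,t\,\theta(g)^{-1}$ with $t\in T_0(\OO')$. It follows that $n\,\theta(n)=1$, and that $\tilde\theta(gsg^{-1})=gs^{-1}g^{-1}$ for $s\in T_0$. Finally, $\tilde\theta$ preserves $G_r$ and the Killing form, and sends $X$ to $-X$. Hence $\chi\circ\tilde\theta=\bar\chi$. \eop

\begin{lemma}
Let $X$ be integrally elliptic at a good place $u\notin S$. Let $f=\otimes f_w\in C_c^\infty(G(\A))$, where $f_u$ is $\bar\chi$ extended by zero and $f_w$ is admissible for $w\neq u$. Then $f$ is $S$-symmetric, with every $\pi_j$ unramified outside $u$ and containing $\chi$ at $u$.
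\end{lemma}

\pf{Proof} Extend $\chi$ trivially to $K=G_r\times\prod_{w\neq u}K_w$. Let $\mathcal E$ be the subspace of $L^2([G])$ on which $K$ acts by $\chi$.

The space $\mathcal E$ is cuspidal. Indeed, let $\phi_N$ be the constant term of $\phi\in\mathcal E$ along a proper parabolic subgroup with unipotent radical $N$. For $\kappa\in G_r\cap g_u^{-1}N(k_u)g_u$ we have $\phi_N(g)=\phi_N(g\kappa)=\chi(\kappa)\phi_N(g)$. So $\phi_N=0$ by lemma 3(a).

Let $\HH$ be the convolution algebra of those $\alpha\in C_c^\infty(G(\A))$ with $\alpha(\kappa g\kappa')=\bar\chi(\kappa\kappa')\alpha(g)$ for $\kappa,\kappa'\in K$. Take $n\in G(k_u)\subset G(\A)$ as in lemma 3(c). On $G(\A)$ put $\tilde\theta=\Int(n)\circ\theta$ and $\tilde\sigma(g)=\tilde\theta(g)^{-1}$. We claim that
\begin{equation}\label{sym}
\alpha\circ\tilde\sigma=\alpha\qquad\text{for all }\alpha\in\HH.
\end{equation}
Away from $u$ this follows from (\ref{gelfand}). At $u$, the function $\alpha$ is supported on $T(\OO_u)G_r$ by lemma 3(b). This group is stable under $\tilde\sigma$, and for $t\in T(\OO_u)$, $\kappa\in G_r$ we have $\tilde\sigma(t\kappa)=\tilde\sigma(\kappa)t$ and $\chi(\tilde\sigma(\kappa))=\chi(\kappa)$. This proves (\ref{sym}).

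In particular $\HH$ is commutative. It is stable under adjoints, it acts on $\mathcal E$ by compact operators, and it kills no nonzero vector of $\mathcal E$. So $\mathcal E$ is the orthogonal sum of finite dimensional joint eigenspaces, which consist of smooth vectors.

Define
$$(c\phi)(g)=\overline{\phi(\theta(g)n^{-1})}.$$
As $n\,\theta(n)=1$, this is an antiunitary involution of $L^2([G])$ with $cR(g)=R(\tilde\theta(g))c$. It preserves $\mathcal E$, because $\chi\circ\tilde\theta=\bar\chi$. By (\ref{sym}),
$$cR(\alpha)c=R(\bar\alpha\circ\tilde\theta)=R(\alpha)^*.$$
Hence $c$ preserves each joint eigenspace. We may therefore choose an orthonormal basis $\{\varphi_j\}$ of $\mathcal E$ with $c\varphi_j=\varphi_j$ and $R(\alpha)\varphi_j=\lambda_j(\alpha)\varphi_j$.

Let $\pi_j$ be the closed span of the translates of $\varphi_j$. The projection to $\mathcal E$ of any translate lies in $R(\HH)\varphi_j$, so $\pi_j\cap\mathcal E=\C\varphi_j$. A $G(\A)$-equivariant orthogonal projection of $\pi_j$ therefore either fixes or kills $\varphi_j$. Thus $\pi_j$ is irreducible. It contains $\chi$ at $u$ and is unramified elsewhere.

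Since $c\varphi_j=\varphi_j$, we have $\overline{\varphi_j(\theta(y))}=\varphi_j(yn^{-1})$. Hence
$$\Phi_f(x,\theta(y))=\sum_j\lambda_j(f)\,\varphi_j(x)\,\varphi_j(yn^{-1}).$$
This is (\ref{expansion}) with $\phi_j=\lambda_j(f)\varphi_j$ and $\phi'_j=R(n^{-1})\varphi_j$. For $v\in S$ both vectors are fixed by $K_v$, and $\pi_{j,v}^{K_v}$ is a line. So they have the same component at $v$.

It remains to check convergence. Let $\|x\|$ be the usual height on $[G]$. The basic estimate for cusp forms, cf.\ [MW, I.2], gives
$$|R(\alpha)\phi(x)|\leq C_{\alpha,d}\,\|\phi\|_2\,\|x\|^{-d}$$
for every $d$ and every cuspidal $\phi\in L^2([G])$. Thus $\sum_j|\lambda_j(\alpha)\varphi_j(x)|^2\leq C_{\alpha,d}^2\|x\|^{-2d}$. By construction $f=\alpha_1*\alpha_2$ with $\alpha_i\in\HH$. So the expansion holds pointwise by Parseval's formula, and by the Cauchy-Schwarz inequality the sum of the absolute values of its terms is $O(\|x\|^{-d}\|y\|^{-d})$. For large $d$ the function $\|x\|^{-d}$ is integrable over any translate of $[H]$, cf.\ the proof of [AGR, Proposition 1]. \eop

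\begin{lemma}
Let $F=k_w$ for a good place $w$, and suppose that $\fh^\perp(F)$ contains an integrally elliptic element $X_0$. Then there are $P\in I$ and a nonempty open subset of $G(F)$ on which $\nabla P$ is a nonzero multiple of an integrally elliptic element.
\end{lemma}

\pf{Proof} Consider the $k$-variety
$$\mathcal V=\{(X,n)\in\fh^\perp\times G\ :\ X\text{ regular semisimple},\ \Ad(n)\theta(X)=-X\}.$$
It is a torsor, under the family of centralizer tori, over a nonempty open subset of $\fh^\perp$. So it is smooth and geometrically irreducible. We claim that on a dense open subset of $\mathcal V$:
\begin{enumerate}
\item[(i)] the double coset $D=Hn\,\theta(H)$ is closed in $G$;
\item[(ii)] the Killing form is nondegenerate on $\fm=\Ad(n^{-1})\fh+\theta(\fh)$.
\end{enumerate}

Both conditions are constructible, so it suffices to verify them on a Zariski dense set of complex points. Choose a compact real form $U$ of $G(\C)$ which contains a compact real form of $H(\C)$. Choose $n_0\in G(\C)$ so that $\theta_0=\Int(n_0)\circ\theta$ preserves $U$, and write $n=n'n_0$. The equation of $\mathcal V$ becomes $\Ad(n')\theta_0(X)=-X$, which is defined over $\R$ for the real structure given by $U$. It has real solutions, since $\fh^\perp$ is defined over $\R$, and elements of ${\rm Lie}(U)$ which are conjugate under $G(\C)$ are conjugate under $U$. As $\mathcal V$ is smooth and irreducible, the real points are Zariski dense.

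At a real point, $\Ad(n)\fm=\fh+\Ad(n')\theta_0(\fh)$ is defined over $\R$. The Killing form is definite on ${\rm Lie}(U)$, so (ii) holds. For (i), embed $U$ in a real orthogonal group of matrices. Then $Dn_0^{-1}=Hn'\theta_0(H)$ is the orbit of the real matrix $n'$ in the complexification of a real orthogonal representation of a compact group. A real vector is a critical point of the norm on its complex orbit, so the orbit is closed by [KN]. This proves the claim.

By lemma 3(c), $\mathcal V$ has an $F$-point over $X_0$. Every neighbourhood of that point in $\mathcal V(F)$ is Zariski dense. So we can choose $(X,n)\in\mathcal V(F)$ satisfying (i) and (ii), with $X$ integrally elliptic. Then
$$Z=\Ad(n^{-1})X=-\theta(X)$$
is integrally elliptic, and its two expressions show that $Z\in\fm^\perp$.

Let $\mathfrak a\subset F[G]$ be the ideal of the smooth closed subvariety $D$. Left translation identifies the tangent space of $D$ at $n$ with $\fm$. The Killing form defines a bi-invariant quadratic form on the tangent bundle of $G$. By (ii) it induces a quadratic form on the normal bundle of $D$, which is an $H\times H$-invariant element of $\mathfrak a^2/\mathfrak a^3$. By complete reducibility, one half of this element lifts to an invariant $P\in\mathfrak a^2$. Thus $P\in I\otimes F$, and for small $Y\in\fg(F)$,
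$$P(n\exp Y)=\tfrac12\langle {\rm pr}\,Y,{\rm pr}\,Y\rangle+\text{terms of degree}\geq3,$$
where ${\rm pr}$ is the orthogonal projection to $\fm^\perp$. It follows that
$$\nabla P(n\exp\epsilon Z)=\epsilon Z+O(\epsilon^2).$$
For a fixed small $\epsilon\neq0$, the element $\epsilon^{-1}\nabla P(g)$ is therefore integrally elliptic at $g=n\exp\epsilon Z$. Write $P$ as an $F$-linear combination of elements of $I$. The condition just obtained is open both in $g$ and in the coefficients. Since $k$ is dense in $F$, we may take $P\in I$. \eop

\section{Triple products and Levi subgroups}

By $(*)$, condition (E) holds as soon as $\fh^\perp(k)$ contains an element which is integrally elliptic at one good place.

\begin{cor}
Let $G_0$ be a split simple group over $k$, not of type $A_1$, and let $S$ be a nonempty finite set of places. There are infinitely many triples $(\pi_1,\pi_2,\pi_3)$ of cuspidal representations of $G_0(\A)$, unramified outside one finite place $u\notin S$, on which the trilinear form
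$$\int_{[G_0]}\phi_1(g)\phi_2(g)\phi_3(g)\,dg$$
is nonzero and does not factor at any place of $S$.
\end{cor}

\pf{Proof} Take $G=G_0^3$ and $H$ the diagonal. Let $G_0$ have rank $l$ and $N$ positive roots. Then $H\backslash G$ has dimension $4N+2l$, and a Borel subgroup of $G$ has dimension $3N+3l$. As $N>l$, the subgroup $H$ is not spherical.

Over a large residue field, the Coxeter torus of $G_0$ is anisotropic and its Lie algebra contains a regular element. Lift this element to $X\in\fg_0(k)$. Then $(X,X,-2X)$ lies in $\fh^\perp(k)$ and is integrally elliptic at that place. So theorem 2 applies. \eop

In particular, for $n\geq3$ the triple product period on $PGL_n$ cannot be expressed, for all cuspidal triples, as a constant times a product of local trilinear forms. This holds even if the local forms are allowed to depend on the global representations.

\begin{cor}
The conclusion of theorem 2 holds for $G=PGL_n$ and $H$ the image of $GL_{n_1}\times\cdots\times GL_{n_s}$, where $\sum n_i=n$, $s\geq3$, and all $n_i\leq n/2$. It also holds for every connected reductive subgroup of such an $H$.
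\end{cor}

\pf{Proof} The $H$-invariants in the adjoint representation have dimension $s-1\geq2$, so $H$ is not spherical. Since all $n_i\leq n/2$, the standard basis can be ordered cyclically so that neighbours lie in different blocks. The cyclic shift with weights $1,\dots,1,d$ then lies in $\fh^\perp$, and has characteristic polynomial $x^n-d$. Take a good place whose residue field has order $\equiv1\bmod n$, and let $d\in k$ reduce to a generator of its multiplicative group. Then $x^n-d$ is irreducible over the residue field, which gives (E). Both hypotheses of theorem 2 pass to subgroups. \eop

\noindent{\bf Remark :} If the cuspidal spectrum of $G$ has multiplicities, theorem 2 concerns particular irreducible subspaces, namely ones stable under $\phi\mapsto\overline{\phi\circ\theta}$. For products of the groups $PGL_n$ there is no such ambiguity.

\section{Compact groups}

Let $k$ be a number field which contains $\sqrt7$ and has at least two real places. Since $-7$ is a square in $\mathbb Q_2$, the extension $k(i)/k$ splits at the places above $2$, and so is unramified at all finite places. Let $G^s$ be a split semisimple group, and let $G$ be its twist by $\theta$ along $k(i)/k$, so that
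$$G(k)=\{g\in G^s(k(i))\ :\ \bar g=\theta(g)\}.$$
Then $G$ is compact at every real place, and $\theta$ descends to $G$. The quotient $[G]$ is compact, every irreducible subrepresentation of $L^2([G])$ is cuspidal, and every connected $k$-subgroup of $G$ is reductive.

\begin{theorem}
Let $H$ be a connected $k$-subgroup of $G$, and $v$ a real place of $k$. Then $H$ is spherical if and only if the period over $H$ factors at $v$ on every irreducible subrepresentation of $L^2([G])$.
\end{theorem}

\pf{Proof} Each $\pi_v$ is an irreducible algebraic representation, and $H(k_v)$ is Zariski dense in $H$. So if $H$ is spherical, theorem 1 gives $\dim{\rm Hom}_{H(k_v)}(\pi_v,\C)\leq1$, and the period factors at $v$.

Suppose now that $H$ is not spherical. Let $u$ be a second real place, and put $S=\{v\}$. We define $I$, $B$ and $S$-symmetry as in section 2, and lemma 1 holds unchanged. We proceed in three steps.

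\begin{enumerate}
\item {\it The groups $K_w$.} At places which split in $k(i)$, including the complex ones, the pair $(G,\theta)$ is isomorphic to $(G^s,\theta)$, and we take $K_w$ as before. At real places take $K_w=G(k_w)$. At an inert finite place $w$, let $K'$ be the group of integral points of $G^s(k_w(i))$, and take $K_w=G(k_w)\cap K'$. This is a $\theta$-stable hyperspecial subgroup. By the Cartan decomposition, distinct double cosets of $K_w$ lie in distinct double cosets of $K'$. So (\ref{gelfand}) holds at every place.

\item {\it The spectral side.} Let $f=\otimes f_w$, where $f_w$ is admissible for $w\neq u,v$, and each of $f_u$, $f_v$ is a convolution of two nonnegative smooth class functions. We show that $f$ is $S$-symmetric.

Let $\mathcal E$ be the space of vectors of $L^2([G])$ fixed by $\prod_{w\neq u,v}K_w$, and $\HH$ the corresponding Hecke algebra away from $u$ and $v$. By (\ref{gelfand}), $\HH$ is commutative. So $\mathcal E$ is an orthogonal sum of finite dimensional isotypic pieces $V_v\otimes V_u\otimes\Lambda$. Here $V_v$ and $V_u$ are irreducible representations of $G(k_v)$ and $G(k_u)$, and $\HH$ acts on $\Lambda$ by a character. We identify $\Lambda$ with the space of highest weight vectors in the piece, using the compact tori obtained by twisting $T_0$.

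Put $c\phi=\overline{\phi\circ\theta}$. As in lemma 4, $c$ preserves the eigenspaces of $\HH$. As $\theta$ inverts the compact tori, $c$ preserves weights. It therefore preserves each piece, and its subspace $\Lambda$. Choose an orthonormal basis of each $\Lambda$ fixed by $c$. Let $\varphi$ be a basis vector, and $\pi$ the representation of $G(\A)$ that it generates. Then $\pi\cap\mathcal E=V_v\otimes V_u$, and it follows as in lemma 4 that $\pi$ is irreducible.

The representation $V_v$ has an antiunitary map $c_v$ with $c_vg=\theta(g)c_v$. It preserves the highest weight line, and we scale it to fix a chosen highest weight vector. Then $c_v^2=1$ by Schur's lemma. Define $c_u$ in the same way. On $\pi\cap\mathcal E$ we have $c=c_v\otimes c_u$, since both maps fix $\varphi$. Taking orthonormal bases of $V_v$ and $V_u$ fixed by $c_v$ and $c_u$, we obtain an orthonormal basis $\{\varphi_j\}$ of $\mathcal E$. Each $\varphi_j$ is fixed by $c$, is a pure tensor in an irreducible representation, and is an eigenvector of $R(f)$, with eigenvalue $\lambda_j(f)$ say. Thus
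$$\Phi_f(x,\theta(y))=\sum_j\lambda_j(f)\,\varphi_j(x)\,\varphi_j(y),$$
and convergence follows as in lemma 4.

\item {\it The geometric side.} The map $\sigma$ acts on $I$. By theorem 1, over $\bar k$ there are linearly independent $\xi,\eta\in V^H$ for some irreducible $V$. The matrix coefficients $p_{\xi,\eta}$ and $p_{\eta,\xi}$ are then distinct. So by (\ref{pxy}) the action of $\sigma$ on $I$ is nontrivial. As $G(k)$ is Zariski dense, there are $q\in I$ and $\gamma_0\in G(k)$ with
$$q(\sigma(\gamma_0))\neq q(\gamma_0).$$

Put $b=1$, $a_u=a_v=\gamma_0$, and $a_w=1$ otherwise. Take $f$ as in step 2, with $f_u(1)>0$, $f_v(1)>0$, and $f_w(\gamma_0)>0$ for $w\neq u,v$. Then $B(a,b)>0$, since $f$ is nonnegative. Choose the support $\Omega_v$ of $f_v$ so small that $q$ does not take the value $q(\gamma_0)$ on $\Omega_v\sigma(\gamma_0)$. Then choose the support of $f_u$ so small that (\ref{pin}) holds, by the argument of step 5 in the proof of theorem 2. A nonzero term of $B_{\{v\}}(a,b)$ would have both $x_v\in\Omega_v\sigma(\gamma_0)$ and $q(x_v)=q(\gamma_0)$. So $B_{\{v\}}(a,b)=0$.
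\end{enumerate}

Lemma 1 now gives a representation on which the period does not factor at $v$. \eop

\noindent{\bf Remark :} A closed connected subgroup of a compact connected semisimple Lie group is conjugate to one defined over the real algebraic numbers. So, after enlarging $k$, every such pair of Lie groups occurs as $(G(k_v),H(k_v))$ in theorem 3. The theorem therefore characterizes all spherical pairs with $G$ semisimple and $H$ connected reductive.

\section{Epilogue}

The argument uses only a second moment of periods. It shows that the period on some members of a family is not a single Euler product. It does not show this for every member, and it does not exclude a sum of two Euler products. We leave the following open.

\medskip
\noindent{\bf Questions:}
\begin{enumerate}
\item Under the hypotheses of theorem 2, is there a cuspidal representation whose period is not a finite sum of Euler products?
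\item For $n\geq3$, is there any triple of cuspidal representations of $PGL_n$ whose triple product period is nonzero and Eulerian?
\item Does the conclusion of corollary 1 hold, apart from the condition on ramification, for groups with no Chevalley involution over $k$? An example is $PGL_1(D)$ for a division algebra $D$ of degree at least $3$.
\end{enumerate}

\end{document}
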